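\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\A}{\mathbb A}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Hybrid subconvexity with an arbitrary factor]
{Hybrid subconvexity bounds for Rankin--Selberg $L$-functions with an arbitrary factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be any cuspidal automorphic representation of $GL(n)$ over $\Q$, and let
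$q$ be a square prime to its level. Let $\sigma$ be a Hecke--Maass cusp form on
$GL(m)$ of principal level $q$ and conductor $q^m$, with bounded spectral parameters.
We prove a subconvexity bound for $L(1/2+it,\pi\times\sigma)$ in the full analytic
conductor when $q$ is a small power of the conductor of $\pi\otimes|\cdot|^{it}$.
The ranks are arbitrary, both forms vary, and no condition is put on the type of
ramification of $\pi$ or on the size of the primes involved. The proof uses wave
packets of Eisenstein series of large rank, Poisson summation, and the determinant
method.
\end{abstract}
\maketitle

\section{Introduction}

The subconvexity problem asks for a power saving over the bound $C^{1/4+\ve}$ for an
$L$-function of analytic conductor $C$. Michel--Venkatesh \cite{MV} completed its
solution in degrees one and two. On $GL(3)$, the first results are those of Li
\cite{Li} and Blomer \cite{Bl} for self-dual forms, and of Munshi \cite{Mu} without
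self-duality. Huang \cite{Hu} obtained bounds for $L(1/2+it,\phi\times\chi)$ and
$L(1/2,\phi\times u_j\times\chi)$ which are subconvex in two parameters at once. See
Lin \cite{Lin} and Berta \cite{Ber} for later work on twists. The $GL(3)$ form is fixed
in all these results. Mitra \cite{Mi} recently treated certain symmetric squares of
growing level.

In general rank, Nelson \cite{N} settled the $t$-aspect, and the spectral aspect under
uniform parameter growth. His bound has exponent $1/2$ in the level, and he raised the
question of lowering this to $1/4+\ve$. Hu--Nelson \cite{HN} treated square levels on
$U(n+1)\times U(n)$ under a similar uniformity condition. For Rankin--Selberg
$L$-functions with two varying levels, there are the results of Holowinsky--Munshi
\cite{HM}, Ye \cite{Ye} and Hu--Michel--Nelson \cite{HMN} on $GL(2)\times GL(2)$, and
of Kumar--Munshi--Singh \cite{KMS} on $GL(3)\times GL(2)$.

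Here we let both forms vary, in all ranks, and allow almost all of the conductor to
come from an arbitrary representation. Let $\pi$ be a unitary cuspidal automorphic
representation of $GL_n(\A)$, where $\A$ is the adele ring of $\Q$, and let $C(\pi,t)$
be the analytic conductor of $\pi\otimes|\cdot|^{it}$. Let $q$ be a square coprime to
the level of $\pi$. Let $\sigma$ be a unitary cuspidal automorphic representation of
$GL_m(\A)$ such that
\begin{itemize}
\item[(a)] $\sigma$ has a nonzero vector fixed by $SO(m)$ and by the principal
congruence subgroup of level $q$ in $GL_m(\hat\Z)$;
\item[(b)] $\sigma$ has conductor $q^m$, and its spectral parameters have absolute value
at most $T_0$.
\end{itemize}
Then $L(1/2+it,\pi\times\sigma)$ has analytic conductor $\asymp(C(\pi,t)q^n)^m$.

\begin{theorem}\label{thm}
Let $\eta>0$, and suppose that $q^{10^4m^2n^2}\le C(\pi,t)\le q^{1/\eta}$. Then
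\[
 L(1/2+it,\pi\times\sigma)\ll_{m,n,\eta,T_0}\big(C(\pi,t)\,q^n\big)^{m/4}q^{-\delta},
 \qquad \delta=\frac1{100(n+1/\eta)^4}.
\]
\end{theorem}

\begin{remark}
As $q\ge C(\pi,t)^\eta$, this saves a power of the full conductor. The form $\pi$ may
have prime level, or any amount of conductor dropping at infinity. For such $\pi$ with
$n\ge3$, even the bound for $L(1/2,\pi)$ in \cite{ST} saves only a power of a logarithm.
The form $\sigma$ need not be a twist of a fixed form. For instance, the theorem covers
$L(1/2+it,\phi\times u)$, where $\phi$ is any varying $GL(3)$ form and $u$ is a Maass
newform for $\Gamma_0(q^2)$ of bounded eigenvalue.
\end{remark}

\begin{remark}
The real goal is the case $q=1$, which is the full subconvexity problem for $GL(n)$.
We do not reach it, since our saving is a power of $q$. The proof also uses in an
essential way that $q$ is a square. We have not optimized the constants.
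\end{remark}

Let us describe the argument. The power $L(s,\sigma\times\tilde\pi)^b$ is attached to an
Eisenstein series $\Phi$ on $GL(N)$, $N=bm$. We choose $b$ so that the convexity length
of this power is slightly larger than the dimension of the space generated by $\Phi$
under $GL_N(\hat\Z)$. A partial sum of the Dirichlet series is the inner product, on
the mirabolic quotient, of $\Phi$ with a Poincar\'e series $F$ made from $\pi$. By Poisson
summation, $F$ is concentrated on pairs consisting of a lattice and a vector $x$ for
which some short dual vector is congruent to $x^{-1}w_1$. Here $w_1$ is fixed, and the
inverse is taken in a commutative algebra of rank $N$ attached to $\Phi$. On the other
hand, $|\Phi|$ does not depend on $x$. So it is enough to show that few short $x$ have
this property, and that lattices in the cusps carry little mass.

Several ideas are borrowed. Wave packets of Eisenstein series, the control of their mass
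in the cusps, and the use of the centre of the enveloping algebra in the Kirillov model
come from \cite{N}. There the Eisenstein series has trivial inducing data and lives on
the smaller group. Our vectors at the primes dividing $q$ are Howe vectors, as in the
orbit method of \cite{NV,HN}. The determinant method is that of Bombieri--Pila
\cite{BP}, in the $p$-adic form due to Heath-Brown \cite{HB}. The idea that a second,
smaller level can help goes back at least to \cite{HM}.

We collect background and local lemmas in \S\ref{s2}, and reduce Theorem \ref{thm} to a
bound for an inner product in \S\ref{s3}. The support of $F$ is studied in \S\ref{s4},
the cusps in \S\ref{s5}, and the counting problem in \S\ref{s6}. These are combined in
\S\ref{s7}. The value of $\ve>0$ may change from line to line. Implied constants may
depend on $m,n,\eta,T_0,\ve$, and we assume that $q$ is large.

\section{Preliminaries}\label{s2}

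\subsection{Parameters and notation}
After replacing $\pi$ by a twist of its dual, we have to bound
$L(1/2,\sigma\times\tilde\pi)$. Let $C=C_fC_\infty$ be the analytic conductor of $\pi$, and
write $Cq^n=q^\alpha$. Choose $N=bm$ with $1\le\alpha-N+1<m+1$, and put $B=2n(m+1)+3$.
The hypothesis of the theorem gives
\begin{equation}\label{N}
 n+2(16B+1)(4B+5+n)\le N\le n+1/\eta .
\end{equation}
Let $p_0\ll\log q$ be the least prime not dividing $C_f$. Let $K=K_0^2=qp_0^{2j_0}$, with
$j_0$ maximal subject to $K^{N-1}\le q^{\alpha-2/N}$. Put
\[
 \Delta=K^{N(N-1)/2},\qquad Y_0=(Cq^n)^{m/2},\qquad R=q^{B/N}.
\]
Then
\begin{equation}\label{par}
 Y_0^b=\Delta q^{1+o(1)},\qquad p_0^{j_0}\ge q^{1/(4N)},\qquad
 CK^{n+1-N}\le Rq^{-1/(2N)}.
\end{equation}
Let $S$ be the set of primes dividing $K$, and let $\Z_S$, $\Q_S$ be the products of the
$\Z_p$, $\Q_p$ over $p\in S$. Note that $\pi$ is unramified at $S$, and that
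$O(1)^{|S|}\ll q^\ve$.

In $G_j=GL_j$, let $U_j$ be the upper unipotent group, and let $P_j$ be the stabilizer of
the row vector $e_j=(0,\dots,0,1)$. Put $\Gamma_j(K)=1+KM_j(\Z_S)$ and
$P_j(K_0)=P_j\cap\Gamma_j(K_0)$. We drop the index when $j=N$, and embed smaller groups in
the upper left corner. Write $[G_j]=G_j(\Q)\backslash G_j(\A)^1$. Let $\psi$ be the
standard character of $\A/\Q$, and also the character $\psi(\sum u_{i,i+1})$ of $U_j$.
We use right Haar measures on $P_j$.

\subsection{$L$-functions}
Let $\Lambda(s)=L_\infty(s,\sigma\times\tilde\sigma)L^S(s,\sigma\times\tilde\sigma)$. The
local exponents of $\pi$ and $\sigma$ are bounded away from $1/2$ \cite{MS}. By
\cite{XL},
\begin{equation}\label{li}
 L(1+\ve,\pi\times\tilde\pi)\ll q^\ve,\qquad L(1+\ve,\sigma\times\tilde\sigma)\ll q^\ve.
\end{equation}

\begin{lemma}\label{Lf}
\emph{(i)} The function $L^S(s,\sigma\times\tilde\pi)$ is entire. It is $\ll q^\ve$ on
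$\Re s=1+\ve$, and $\ll Y_0q^\ve(1+|s|)^{O(1)}$ on $\Re s=-\ve$.

\emph{(ii)} For $1/4\le\Re s\le1$ we have
$(s-1)\Lambda(s)\ll K^{m^2(1-\Re s)/2}q^\ve(1+|s|)^{O(1)}$.
\end{lemma}

\begin{proof}
If $p^k\|q$, then $\sigma_p$ has depth at most $k-1$, so the slopes of its Langlands
parameter are at most $k-1$ \cite{ABPS}. By (b) they all equal $k-1\ge1$. Hence
$L_p(s,\sigma\times\tilde\pi)=1$ for $p\mid q$. Part (i) follows from \eqref{li},
Cauchy--Schwarz and the functional equation.

For (ii), let $p^k\|K$, and let $d$ be the degree of $L_p(s,\sigma\times\tilde\sigma)$. By
the bound on slopes, the conductor exponent of $\sigma_p\times\tilde\sigma_p$ is at most
$m^2k-d$. The inverse roots of $L_p$ have modulus at most $p$. By self-duality, at most
$d/2$ of them have modulus greater than $1$. So the local $\gamma$-factor is
$\ll p^{m^2k(1/2+O(\ve))}$ on $\Re s=-\ve$. Now apply \eqref{li} and
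Phragm\'en--Lindel\"of to $s(s-1)\Lambda(s)$.
\end{proof}

\subsection{Local vectors}
We realize irreducible generic unitary representations in their Whittaker models. The
\emph{Kirillov function} $W|_{P_j}$ determines $W$, and the norm
$\|W\|^2=\int_{U_j\backslash P_j}|W|^2$ is invariant \cite{Be,Ba}.

Let $t_j=\diag(K^{1-j},\dots,K^{-1},1)\in G_j(\Q_S)$, and let $\chi$ be the character
$\psi(K^{-1}\sum g_{i,i+1})$ of $P_j(K_0)$. Define $W_j$ on $P_j(\Q_S)$ by
\[
 W_j(ut_jg)=\psi(u)\chi(g)\qquad(u\in U_j(\Q_S),\ g\in P_j(K_0)),
\]
and by $W_j=0$ elsewhere. Put $\nu=\|W_N\|^2$. Note that $|\det t_N|=\Delta$.

\begin{lemma}\label{howe}
Let $\rho$ be an irreducible generic representation of $G_j(\Q_S)$ with a nonzero
$\Gamma_j(K)$-fixed vector. Let $W\in\rho$ have Kirillov function $W_j$. Then there is
$\tau\in M_j(\Z_S)$, with $\tau_{li}=\delta_{l,i+1}$ for $i<j$, such that
\begin{equation}\label{eig}
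 \rho(1+X)W=\psi(K^{-1}\tr\tau X)W\qquad(X\in K_0M_j(\Z_S)).
\end{equation}
Up to a scalar, $W$ is the only solution of \eqref{eig}, and it is an eigenvector of
$\Z_S[\tau]^\times$.
\end{lemma}

\begin{proof}
First, a function on $P_j(\Q_S)$ which transforms by $\psi$ on the left and by $\chi$ on
the right is a multiple of $W_j$. Indeed, suppose it is nonzero at $h\in G_{j-1}$. The
action of the last column gives $Ke_{j-1}h\equiv e_{j-1}\pmod{K_0}$. So
$h\in K^{-1}P_{j-1}\Gamma_{j-1}(K_0)$, and we use induction on $j$.

By the Iwasawa decomposition, some $\Gamma_j(K)$-fixed vector $W''$ is nonzero at a
diagonal matrix. This matrix must be $t_ja$ with $a_i/a_{i+1}\in\Z_S$. Let $W'$ be the
average of $\rho(a)W''$ over $\Gamma_j(K)$. The Iwahori factorization gives
$W'(t_j)=W''(t_ja)\ne0$. Decompose $W'$ under the abelian group
$\Gamma_j(K_0)/\Gamma_j(K)$. A component which is nonzero at $t_j$ satisfies \eqref{eig}
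for a matrix $\tau'$ with ones on the subdiagonal and zeros below it. The matrix whose
columns are the first columns of $1,\tau',\dots,\tau'^{j-1}$ lies in $U_j(\Z_S)$, and it
conjugates $\tau'$ to the required shape. So \eqref{eig} has a nonzero solution. By the
first paragraph, every solution is a multiple of $W$. Finally, $\Z_S[\tau]^\times$
preserves \eqref{eig}.
\end{proof}

\begin{lemma}\label{jac}
Let $\rho_1,\rho_2$ be unitary representations of $G_j(\Q_S)$, $G_{N-j}(\Q_S)$ as in
Lemma \ref{howe}. For $z\in i\R$, let $f_z$ be the vector in the representation induced
from $\rho_1|\cdot|^{z(N-j)/N}\otimes\rho_2|\cdot|^{-zj/N}$ whose Jacquet integral has
Kirillov function $W_N$. Then $\|f_z\|^2\ll\nu q^\ve$, and
$f_z=K^{zj(N-j)/2}f_0$ on $G(\Z_S)$.
\end{lemma}

\begin{proof}
The Jacquet integral is an isometry up to a bounded factor at each prime
\cite[Appendix A]{FLO}. This gives the first claim.

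Regard sections as functions on $G(\Z_S)$, and let $J_z(f)$ be the Jacquet integral of
$f$ at $t_N$. By the uniqueness in Lemma \ref{howe}, $f_z=f_0/J_z(f_0)$. Let
$w=\left(\begin{smallmatrix}0&1_j\\1_{N-j}&0\end{smallmatrix}\right)$, and let $f$ be a
$\Gamma(K)$-fixed section supported on the double coset of $w$. Then $f(wut_N)=0$ unless
$t_N^{-1}ut_N\in\Gamma(K)$, and for such $u$ we have $\psi(u)=1$. So $J_z(f)$ depends on
$z$ only through the value of the twisting character at $wt_Nw^{-1}$, which is
$K^{-zj(N-j)/2}$. By Lemma \ref{howe} for $\rho_1$ and $\rho_2$, we can choose $f(w)$ so
that $J_0(f)\neq0$. By the proof of that lemma, each $\Gamma(K_0)$-component of $f$ that
contributes to $J_z(f)$ is a multiple of a $U(\Z_S)$-translate of $f_0$. Hence
$J_z(f)/J_z(f_0)$ is independent of $z$.
\end{proof}

Every $f\in C_c^\infty(U_n(\R)\backslash P_n(\R),\psi)$ is the Kirillov function of a
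smooth vector $W[f]\in\pi_\infty$ \cite[Proposition 5]{J}.

\begin{lemma}\label{cap}
For $X\in\mathfrak{gl}_n(\R)$ we have $XW[f]=W[\sum_{i=0}^nc_iD_if]$. Here
$c_i\ll C_\infty$, and the $D_i$ are differential operators on $P_n(\R)$ with smooth
coefficients, independent of $\pi$.
\end{lemma}

\begin{proof}
Let $\lambda(W)=W(1)$, and let $\mathfrak U$ be the enveloping algebra of $P_n$. It
suffices to show that $\lambda E_{nj}=\sum c_i\lambda X_{ij}$, with $X_{ij}\in\mathfrak U$
independent of $\pi$. Put $A_{ij}=E_{ij}+(u+i-1)\delta_{ij}$ and
\[
 \mathcal C_j(u)=\sum_{\varsigma\in S_j}\operatorname{sgn}(\varsigma)
 A_{1\varsigma(1)}\cdots A_{j\varsigma(j)}.
\]
By Capelli's theorem $\mathcal C_n(u)$ is central. It acts on $\pi_\infty$ as a polynomial
$\sum c_iu^{n-i}$ whose roots are, up to sign and a fixed shift, the parameters of the
infinitesimal character. Thus $c_i\ll C_\infty$.

If $\varsigma(i)>i+1$ for some $i$, move the first such factor to the left. This factor
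and all the commutators produced are of the form $E_{l\varsigma(i)}$ with $l\le i$, so
$\lambda$ kills the term. The remaining terms give
\[
 \lambda\,\mathcal C_n(u)=\sum_{j=1}^n(-2\pi i)^{n-j}\lambda A_{nj}\,\mathcal C_{j-1}(u).
\]
Here $\mathcal C_{j-1}(u)\in\mathfrak U[u]$ is monic of degree $j-1$. Comparing the
coefficients of $u^{j-1}$ for $j=n,\dots,1$ in turn proves the claim.
\end{proof}

\subsection{Eisenstein series}\label{eis}
Let $s\in(i\R)^c$ have distinct coordinates, and let $\Sigma_s$ be the representation of
$G_j(\A)$, $j=cm$, induced from $\bigotimes\sigma|\cdot|^{s_i}$. It is irreducible and
generic, and it has $\Gamma_j(K)$-fixed vectors. For a prime $\ell\notin S$, let
$W_{s,\ell}$ be the spherical Whittaker function with $W_{s,\ell}(1)=1$. Let
$W_{s,\infty}$ be Jacquet's completed $SO(j)$-invariant Whittaker function. It is entire
and symmetric in the spectral parameters, and it is bounded on compact sets when their
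real parts are bounded. For $x\in\Sigma_{s,S}$, put
$W_s[x]=x\otimes\bigotimes_{v\notin S}W_{s,v}$. Let $E_s[x]$ be the Eisenstein series
with Whittaker coefficient $W_s[x]$. We use three standard facts, for
$\Gamma_j(K)$-fixed $x$.

(E1) Let $y\le1$. Let $\Psi_y$ be the indicator function of the column vectors in $\A^j$
which are integral at all primes and have length at most $y$ at infinity. Write
$\mathbf e=(1,0,\dots,0)^t$. Then
\[
 \int_{\substack{U_j(\A)\backslash G_j(\A)\\ d\le|\det g|\le2d}}
 |W_s[x](g)|^2\,\Psi_y(g^{-1}\mathbf e)\,dg\ll q^\ve y^jd^{1+\ve}\|x\|^2 .
\]
To see this, majorize by the Rankin--Selberg integral of the dual Whittaker function at
$1+\ve$. The primes outside $S$ are bounded by \eqref{li}, and the archimedean factor by
Stade's formula \cite{St}. At $S$, the integral at $1$ is $\ll q^\ve\|x\|^2$. Passing to
$1+\ve$ costs $q^\ve$, because a $\Gamma_j(K)$-fixed Whittaker function vanishes unless
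$|\det g|\le K^{j(j-1)/2}|e_jg|^j$.

(E2) Let $D(s)=\prod_{i<k}(s_i-s_k)$. Integrating over $\sum s_i=0$, we have
\[
 \int_{[G_j]}\Big|\int D(s)E_s[x_s]\,ds\Big|^2
 \ll q^\ve\int(1+|s|)^{O(1)}\|x_s\|^2\,|ds| .
\]
Indeed, by the formula for the Whittaker coefficient of an Eisenstein series \cite{Sh},
the Rankin--Selberg formula for the norm of a cusp form, and \cite[Appendix A]{FLO}, the
section defining $E_s[x]$ has norm
\[
 \ll q^\ve\|x\|\,\big|\operatorname{Res}_{1}\Lambda\big|^{c/2}
 \prod_{i<k}|\Lambda(1+s_i-s_k)| .
\]
Now use Lemma \ref{Lf}(ii) and Langlands' Plancherel formula \cite[VI.2]{MW}.

(E3) Let $c=b$. The constant term of $E_s[x]$ along the parabolic subgroup of type
$(j,N-j)$ is a sum over $I\subset\{1,\dots,b\}$ with $m|I|=j$ \cite[II.1.7]{MW}. Let $k$
lie in the maximal compact subgroup, with $k_\infty\in SO(N)$. At $\diag(g_1,g_2)k$, the
term indexed by $I$ is, up to a constant factor,
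\[
 \delta_j^{1/2}(g_1,g_2)\,\Lambda_I(s)\,(E_{s_I}\otimes E_{s_{I^c}})[f_{I,s}(k_S)](g_1,g_2),
 \qquad\Lambda_I(s)=\prod_{i\in I,\,l\notin I}\Lambda(1+s_i-s_l).
\]
Here $\delta_j$ is the modular character, and $f_{I,s}$ is the vector in the representation
induced from $\Sigma_{s_I,S}\otimes\Sigma_{s_{I^c},S}$ whose Jacquet integral is $x$. This
follows from the functional equation of the Eisenstein series and \cite{Sh}, since an
intertwined section is determined by the Whittaker coefficient of its Eisenstein series.

\section{Initial setup}\label{s3}

\subsection{A Poincar\'e series}
We define a $(U,\psi)$-equivariant function $W^\flat=\prod W^\flat_v$ on $P(\A)$. At $S$,
take $W^\flat_S=W_N$. For a prime $\ell\notin S$, let $W_\ell^\flat$ be right
$P(\Z_\ell)$-invariant, with
\[
 W^\flat_\ell(a)=\delta^{1/2}(a)\,s_\lambda(\alpha_{\pi,\ell}),\qquad
 a=\diag(\ell^{\lambda_1},\dots,\ell^{\lambda_{N-1}},1).
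\]
Here $\delta$ is the modular character of the Borel subgroup of $G$, and
$\alpha_{\pi,\ell}$ is the list of inverse roots of $L(s,\pi_\ell)$. The Schur polynomial
$s_\lambda(\alpha_{\pi,\ell})$ is zero unless $\lambda$ is a partition with at most $n$
parts. At infinity, take a smooth bump function supported, modulo $U(\R)$, near a diagonal
matrix at which $W_{0,\infty}\neq0$. Then the entire function
\[
 Z(u,s)=\int_{U(\R)\backslash P(\R)}W_{s,\infty}\overline{W^\flat_\infty}\,|\det|^{u-1}
\]
is bounded in vertical strips, and is $\gg1$ near $(1/2,0)$. By compactness of the set of
spectral parameters, finitely many bump functions suffice. Put
\[
 F(g)=\sum_{\gamma\in U(\Q)\backslash P(\Q)}W^\flat(\gamma g).
\]

\subsection{Reduction to partial sums}
Fix a nonzero $V\in C_c^\infty((1,2))$ with $V\ge0$, and let $\tilde V$ be its Mellin
transform. Write $\zeta\in\mathbb C^b$ as $\zeta_i=u+s_i$ with $\sum s_i=0$. Set
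\[
 \mathcal D(\zeta)=\tilde V(1-u)\,e^{\sum s_i^2}D(s)^2Z(u,s)
 \prod_{i=1}^bL^S(\zeta_i,\sigma\times\tilde\pi),
 \qquad
 \cS(Y)=\int_{\Re\zeta_i=2}\mathcal D(\zeta)\prod_iY_i^{\zeta_i}\,d\zeta .
\]
For $Y\in\R_{>0}^b$, put $X=\prod Y_i$, $M=X/\Delta$ and $H=\max Y_i/Y_k$.

\begin{proposition}\label{prop}
If $q^{3/4}\le M\le q^2$, then $\cS(Y)\ll XH^bq^{-1/(8N^2)+\ve}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm}, assuming Proposition \ref{prop}]
Shifting each contour to $1+\ve$ or $-\ve$ and using Lemma \ref{Lf}(i), we get
\[
 \cS(Y)\ll q^\ve\prod_i\min(Y_i,Y_0)(Y_i+1/Y_i)^\ve .
\]
Let $\delta_1=1/(40N^3)$. We recover $\mathcal D(\zeta)$, for $\zeta_i=1/2+O(1/\log q)$,
by Mellin inversion. By the last bound, those $Y$ for which some $Y_i/Y_0$ lies outside
$[q^{-\delta_1},q^{\delta_1}]$ contribute $\ll Y_0^{b/2}q^{-\delta_1/2+\ve}$. For the other
$Y$, Proposition \ref{prop} applies by \eqref{par}. They contribute
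$\ll Y_0^{b/2}q^{5b\delta_1/2-1/(8N^2)+\ve}$, which is smaller.

The function $1/L_{p_0}(\zeta,\sigma\times\tilde\pi)$ has at most $mn$ zeros within
$O(1/\log q)$ of $1/2$. Choose $b$ circles about $1/2$, of radius $O(1/\log q)$, at
distance $\gg1/\log q$ from one another and from these zeros. Let $\zeta_i$ be a point of
the $i$th circle where $|L(\zeta,\sigma\times\tilde\pi)|$ is largest. The maximum principle
gives
\[
 |L(1/2,\sigma\times\tilde\pi)|^b\ll q^\ve|\mathcal D(\zeta)|
 \ll Y_0^{b/2}q^{-1/(80N^3)+\ve}.
\]
Since $b\le N\le n+1/\eta$, the theorem follows.
\end{proof}

\subsection{The wave packet}
Let $x_s\in\Sigma_{s,S}$ have Kirillov function $W_N$. Define
\[
 \beta(s)=e^{\sum s_i^2}D(s)^2\prod Y_i^{s_i},\qquad
 \Phi=\int_{\Re s=0,\ \sum s_i=0}\beta(s)E_s[x_s]\,ds .
\]
By (E2), the integral converges in $L^2$ with all its derivatives, and
\begin{equation}\label{norm}
 \int_{[G]}|\Phi|^2\ll\nu q^\ve.
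\end{equation}
The restriction of $\Sigma_{s,S}$ to $G(\Z_S)$ does not depend on $s$. Hence neither does
the matrix $\tau$ of Lemma \ref{howe}, nor the character by which $\cO^\times$ acts on
$x_s$, where $\cO=\Z_S[\tau]$. So $|\Phi|$ is right invariant under
\begin{equation}\label{inv}
 \R_{>0}\,SO(N)\times\cO^\times\times\prod_{\ell\notin S}G(\Z_\ell).
\end{equation}
The shape of $\tau$ shows that $z\mapsto ez$ is a bijection from $\cO$ onto $\Z_S^N$.

Give $P(\Q)\backslash P(\A)$ the measure $d\mu=V(M|\det g|)\,dg$. We unfold $F$ and open
$V$ by Mellin inversion. The local integrals are $Z(u,s)$ at infinity and
$\nu\Delta^{u-1}$ at $S$. At $\ell\notin S$, Shintani's formula and Cauchy's identity give
$\prod_iL_\ell(u+s_i,\sigma\times\tilde\pi)$. Therefore
\begin{equation}\label{unf}
 \int\Phi\overline F\,d\mu=\frac{\nu\,\cS(Y)}{2\pi i\,X}.
\end{equation}
Parseval's identity, applied one column at a time, gives
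\begin{equation}\label{pars}
 \int|F|^2d\mu=\int_{U(\A)\backslash P(\A)}|W^\flat(g)|^2V(M|\det g|)\,dg\ll\nu q^\ve .
\end{equation}
In the last step we used $V(y)\ll y^\ve$ and \eqref{li}.

\section{Applying Poisson summation}\label{s4}

\begin{lemma}\label{supp}
There is a column vector $w_1\in\Z_S^N$ with the following properties.

\emph{(i)} The vectors $\tau^iw_1$, $0\le i<N-n$, are linearly independent modulo $p_0$.

\emph{(ii)} We have $F=F_1+F_2$, where $\int|F_2|^2d\mu\ll\nu q^{-10}$, and $F_1(g)=0$
unless there is $w\in\Q^N$ with
\begin{equation}\label{w}
 g_\ell^{-1}w\in\Z_\ell^N\ \ (\ell\notin S),\qquad
 g_S^{-1}w\in w_1+K_0\Z_S^N,\qquad |g_\infty^{-1}w|\le R .
\end{equation}
\end{lemma}

\begin{proof}
Let $U'\subset U$ consist of the matrices whose upper left $n\times n$ block is the
identity, and put $Q=G_nU'$. Each $W_v^\flat$ is supported on $Q(\Q_v)\Omega_v$, for a
compact set $\Omega_v$ specified below. We claim that, for $\omega\in\Omega_v$ and
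$h\in G_n(\Q_v)$,
\begin{equation}\label{phi}
 W_v^\flat(h\omega)=|\det h|^{(N-n)/2}\,\varphi_v(e_nh)(h),
\end{equation}
where $\varphi_v$ is a Schwartz function on $\Q_v^n$, depending on $\omega$, with values
in the Whittaker model of $\pi_v$. We also locate the Fourier transform
$\hat\varphi_v(y)=\int\varphi_v(\xi)\psi(\xi y)\,d\xi$.

For $\ell\notin S$, take $\Omega_\ell=P(\Z_\ell)$, and let $W^\circ$ be the normalized
newvector of $\pi_\ell$. If $\pi_\ell$ is unramified, then
$\varphi_\ell=1_{\Z_\ell^n}W^\circ$. Otherwise put
$\varphi_\ell(e_nk)=\pi_\ell(k)^{-1}W^\circ$ for $k\in G_n(\Z_\ell)$, and $\varphi_\ell=0$
elsewhere. Then \eqref{phi} is the formula for $W^\circ$ in \cite{Ma,Miy}. In both cases
$\varphi_\ell$ is periodic modulo $C_f$, so $\hat\varphi_\ell$ is supported on
$C_f^{-1}\Z_\ell^n$.

At $S$, take $\Omega_S=t'P(K_0)$, where $t'=\diag(K^{n-N}1_n,K^{n+1-N},\dots,1)$. Apply
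Lemma \ref{howe} to $\pi_S$. Let $W^\circ$ be the resulting vector, and let $c$ be the last
column of its matrix. Then \eqref{phi} holds with $\varphi_S(\xi)$ a constant multiple of
\[
 1_{\xi\equiv e_n\,(K_0)}\,\psi(-\xi c/K)\,W^\circ.
\]
So $\hat\varphi_S$ is supported on $K^{-1}(c+K_0\Z_S^n)$.

At infinity, take $\Omega_\infty$ inside the group of lower triangular matrices in
$G_{N-1}(\R)$ whose upper left $n\times n$ block is the identity. This group is a
complement to $Q(\R)$. Choose $h_\xi$ with $e_nh_\xi=\xi$, and put
\[
 \varphi_\infty(\xi)=\pi_\infty(h_\xi)^{-1}W[f_\xi],\qquad
 f_\xi(p)=|\det ph_\xi|^{(n-N)/2}W^\flat_\infty(ph_\xi\omega).
\]
This is independent of the choice of $h_\xi$, and has compact support in
$\R^n\setminus\{0\}$. By Lemma \ref{cap}, its $\xi$-derivatives of order $i$ have $d$th
Sobolev norm $\ll C_\infty^{i+d}$. Using a smooth frequency cutoff, write
$\varphi_\infty=\varphi_1+\varphi_2$ with $\hat\varphi_1$ supported on
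$|y|\le C_\infty q^\ve$. Then every Sobolev norm of $\varphi_2(\xi)$ is
$\ll q^{-A}(1+|\xi|)^{-A}$ for all $A$. Through \eqref{phi}, this gives a decomposition
$F=F_1+F_2$.

The identity in \eqref{pars} holds for $F_2$ as well. Using $V(y)\ll y^2$, we get
\[
 \int|F_2|^2d\mu\ll\nu X^2\sup_\omega\int_{U_n(\R)\backslash G_n(\R)}
 |\varphi_2(e_nh)(h)|^2|\det h|^3\,dh .
\]
Write $h=|\xi|pk$ with $\xi=e_nh$, $p\in P_n(\R)$ and $k\in O(n)$, so that
$|\det h|\,dh=d\xi\,dp$. For any Whittaker function $W$, the quantity $|\det p|\,|W(p)|$ is
bounded by finitely many derivatives of $W$ at $p$. This is because $|\det p|$ is a
monomial in the simple roots of the diagonal part of $p$. Hence the last integral is
$\ll q^{-A}$ for all $A$, which gives the bound for $F_2$.

Next, $F_1(g)=\sum_{\gamma\in Q(\Q)\backslash P(\Q)}F_0(\gamma g)$, where $F_0$ is the
corresponding sum over $U_n(\Q)\backslash G_n(\Q)$. If $F_0(g)\ne0$, then $g=uh\omega$ with
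$u\in U'(\A)$, $h\in G_n(\A)$ and $\omega\in\prod\Omega_v$. Let $x\in\A^n$ consist of the
first $n$ entries of the $(n+1)$st column of $u$. Let $\varphi$ be the product of
$\varphi_1$ and the finite $\varphi_v$, and regard its values as cusp forms in $\pi$. By
their Whittaker expansions, and since $\varphi(0)=0$,
\[
 |F_0(g)|=|\det h|^{(N-n)/2}\Big|\sum_{\xi\in\Q^n}\psi(\xi x)\,\varphi(\xi h)(h)\Big|.
\]
By Poisson summation, there is $r\in\Q^n$ such that $y=h^{-1}(x-r)$ lies in the support of
$\hat\varphi$. The rational vector $w'=(r,1,0,\dots,0)^t$ satisfies
$g^{-1}w'=\omega^{-1}(-y,1,0,\dots,0)^t$. Put
\[
 w=C_fK^{n+1-N}w',\qquad w_1=C_f(-c,1,0,\dots,0)^t .
\]
Then \eqref{w} follows from the supports found above and \eqref{par}. The existence of
such a $w$ is left $P(\Q)$-invariant, so (ii) holds. Part (i) holds because the last
nonzero coordinate of $\tau^iw_1$ is a unit in position $n+1+i$.
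\end{proof}

\section{Contribution from the cusps}\label{s5}

For $g\in G(\A)$, let $L_g=\{x\in\Q^N:xg_f\in\hat\Z^N\}$, with length $|xg_\infty|$. This
lattice has covolume $|\det g|$. Its dual $L_g^*$ consists of the rational columns $w$ with
$g_f^{-1}w$ integral, with length $|g_\infty^{-1}w|$. Let $n_y(g)$ be the number of nonzero
$w\in L_g^*$ of length at most $y$.

\begin{lemma}\label{cusp}
For $y\le1$ we have $\int_{[G]}|\Phi|^2n_y\ll\nu q^\ve H^{2b}y$.
\end{lemma}

\begin{proof}
Let $U^{(j)}\subset U$ be the subgroup with off-diagonal entries only in the first $j$
rows. Let $\Phi^{(j)}$ be the Fourier coefficient of $\Phi$ along $U^{(j)}$ for the
character $\psi(u_{12}+\dots+u_{j-1,j})$. We unfold the sum over $w$, and apply Parseval's
identity one row at a time. This gives
\[
 \int_{[G]}|\Phi|^2n_y=\sum_{j=1}^N
 \int_{U^{(j)}(\A)G_{N-j}(\Q)\backslash G(\A)^1}|\Phi^{(j)}(g)|^2\,\Psi_y(g^{-1}\mathbf e)\,dg,
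\]
where now $G_{N-j}$ is the lower right block. The term $j=N$ is $\ll\nu q^\ve y^N$ by (E1).

Let $j<N$. Write $g=\diag(g_1,g_2)k$ and $d=|\det g_1|=|\det g_2|^{-1}$. Apply (E3), and
take the Whittaker coefficient in $g_1$. It is enough to treat one set $I$. Write
$s=s'+z\epsilon$. Here $s'$ has sum zero on both $I$ and $I^c$, while $\epsilon_i=(N-j)/N$
on $I$ and $\epsilon_i=-j/N$ on $I^c$. By Lemma \ref{jac}, the contribution of $I$ to
$\delta_j^{-1/2}\Phi^{(j)}(g)$ is a constant times
\[
 \int\Xi(s',d)\,(W_{s'_I}\otimes E_{s'_{I^c}})[f_{I,s'}(k_S)](g_1,g_2)\,ds',
\]
where
\[
 \Xi(s',d)=\int_{\Re z=0}\beta(s'+z\epsilon)\Lambda_I(s'+z\epsilon)
 \big(dK^{j(N-j)/2}\big)^z\,dz .
\]
The zeros of $\beta$ cancel the poles of $\Lambda_I$, so we may move the contour to
$\Re z=-3/4$. On that line, Lemma \ref{Lf}(ii) contributes $K^{3j(N-j)/8}$, which cancels
the power of $K$ in the integrand. Also $|\prod Y_i^{s_i}|\le H^b$ there. Using the better
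of the two contours, we get
\[
 \Xi(s',d)\ll q^\ve\,|D(s'_{I^c})|\,e^{-|s'|^2/2}\min(1,H^bd^{-3/4}).
\]
The factor $\delta_j$ cancels against the Haar measure. Now apply Cauchy--Schwarz in $s_I'$,
then (E2) in $g_2$, then (E1) in $g_1$. Finally integrate over $k$, using the norm bound in
Lemma \ref{jac}. A dyadic range of $d$ contributes
\[
 \ll\nu q^\ve y^jd^{1+\ve}\min(1,H^{2b}d^{-3/2}).
\]
Summing over these ranges proves the lemma.
\end{proof}

\section{Applying the determinant method}\label{s6}

Call $x\in L_g$ \emph{active} if it has length at most $2$, if $xg_S=ez$ with
$z\in\cO^\times$, and if there is $w\in L_g^*$ of length at most $R$ with
\begin{equation}\label{act}
 z\,g_S^{-1}w\equiv w_1\pmod{K_0}.
\end{equation}

\begin{lemma}\label{count}
Suppose that $L_g$ has covolume $\asymp1/M$, and a basis of vectors of length
$\ll q^{-1/(2N)}$. Then the number of active vectors is $\ll Mq^{-1/(4N^2)+\ve}$.
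\end{lemma}

\begin{proof}
Put $J=q^{1/(4N)}$. Fix a class $x_0$ in $L_g/p_0L_g$; there are $\ll q^\ve$ classes. Choose
$h\in L_g$, of length $\ll p_0q^{-1/(2N)}$, with $hg_{p_0}\equiv x_0g_{p_0}\tau\pmod{p_0}$.
We claim that for every $x\equiv x_0\pmod{p_0}$, the set
\[
 \cK=\{k\in p_0\Z:\ |k|\le J,\ x+kh\text{ is active}\}
\]
has $\ll Jq^{-1/(4N^2)+\ve}$ elements. Summing this over the $O(M)$ vectors $x\equiv x_0$ of
length $O(1)$ counts each active vector in the class $\gg J/p_0$ times. So the claim implies
the lemma.

After translating $k$, we may assume that $0\in\cK\subset[-2J,2J]$. Write $xg_S=ez$ and
$hg_S=ez\theta$. Then $\theta\in\cO$ and $\theta\equiv\tau\pmod{p_0}$. For $k\in\cK$, choose
$w(k)$ as in \eqref{act}, so that
\begin{equation}\label{pen}
 (1+k\theta)\,g_S^{-1}w(k)\equiv z^{-1}w_1\pmod{K_0}.
\end{equation}
Pairing with the given basis identifies $w(k)$ with a vector in $\Z^N$ of size $O(R)$. Let
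$p_0^a$ be the largest power of $p_0$ not exceeding $q^{1/(4N^2)}$. By \eqref{par},
$Na\le j_0$.

\emph{Step 1. If $k_1,\dots,k_{N-n}\in\cK$ are distinct modulo $p_0^a$, then the $w(k_i)$
are linearly independent.} Suppose that $\sum c_iw(k_i)=0$, with integers $c_i$ having no
common factor. By \eqref{pen},
\[
 \sum_ic_i\prod_{l\ne i}(1+k_l\theta)\,w_1\equiv0\pmod{p_0^{j_0}}.
\]
By Lemma \ref{supp}(i), the polynomial $\sum_ic_i\prod_{l\ne i}(1+k_lT)$ vanishes modulo
$p_0^{j_0}$. So does its reverse $\sum_ic_i\prod_{l\ne i}(T+k_l)$. Take $T=-k_i$, where
$p_0\nmid c_i$. We find that $p_0^{j_0}$ divides $\prod_{l\ne i}(k_l-k_i)$, which contradicts
$Na\le j_0$.

\emph{Step 2. A bound for the rank.} Let $\mathcal V$ be the space of $\Q$-valued functions
on $\cK$ spanned by the $N$ coordinates of $w(k)$, and let $t=\dim\mathcal V$. If $t<N-n$,
the claim follows from Step 1. So assume that $t\ge N-n$.

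By \eqref{pen}, the vectors $(w(k),kw(k))\in\Z^{2N}$ lie, modulo $K_0$, in a module with
$N+1$ generators. Put $\rho=4B+5$. The minors of size $N+1+\rho$ formed from these vectors
are then divisible by $K_0^\rho\ge q^{2B+5/2}$. They are also
$\ll(JR)^{2N}=q^{2B+1/2}$, so they vanish. Thus $\dim(\mathcal V+k\mathcal V)\le N+\rho$. By
induction on $i$, the subspace
\[
 \mathcal V_i=\{f:\ f,kf,\dots,k^if\in\mathcal V\}
\]
has codimension at most $i(\rho+n)$ in $\mathcal V$. We take $i=16B+1$. By \eqref{N}, this
codimension is at most $(N-n)/2$.

\emph{Step 3. An auxiliary prime.} Choose a nonzero $t\times t$ minor of the matrix
$(w(k))_{k\in\cK}$, taken at points $k_1',\dots,k_t'$. It is $O(q^B)$, so there is a prime
$\varpi\asymp q^{1/(8N)}$ which does not divide it. Let $\mathcal M\subset\mathcal V$ be the
module of functions with values in $\Z_{(\varpi)}$. Evaluation at the $k_l'$ identifies
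$\mathcal M$ with $\Z_{(\varpi)}^t$.

Consider a class $k_0$ modulo $\varpi$ which contains no $k_l'$. Each $k_l'-k_0$ is a unit
at $\varpi$. Hence $(k-k_0)^i(\mathcal V_i\cap\mathcal M)$ is a direct summand of $\mathcal M$,
of corank at most $(N-n)/2$. Its elements are divisible by $\varpi^i$ on the class $k_0$. So
the matrix $(w(k))_{k\equiv k_0}$ is congruent modulo $\varpi^i$ to a matrix of rank at most
$(N-n)/2$. Its minors of size $N-n$ therefore have $\varpi$-adic valuation at least
$i(N-n)/2$. These minors are $O(R^{N-n})$, while $\varpi^{i/2}\gg Rq^{1/(16N)}$. So they
vanish. By Step 1, the elements of $\cK$ in the class $k_0$ occupy fewer than $N$ classes
modulo $p_0^a$.

At most $N$ classes modulo $\varpi$ were excluded, and $\varpi p_0^a\le J$. Hence
$|\cK|\ll J/\varpi+J/p_0^a$, which proves the claim.
\end{proof}

\section{Completion of the proof}\label{s7}

\begin{proof}[Proof of Proposition \ref{prop}]
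Let $\mathcal A\subset P(\Q)\backslash P(\A)$ be the set on which \eqref{w} has a solution.
Let $\mathcal B$ be the part of the group \eqref{inv} whose scalar lies in $[1,2]$. The Haar
measure of $G(\A)$ on $P(\A)\mathcal B$ is the product of $|\det p|^{-1}dp$ and a measure on
$\mathcal B$. The latter has mass $\gg q^{-\ve}$, since $\cO^\times$ has density at least
$\prod_{p\in S}(1-1/p)^N$ in $\cO$.

Suppose that $\gamma g\in\mathcal A\mathcal B$ with $\gamma\in G(\Q)$, and let $w$ be the
corresponding solution of \eqref{w}. Then $x=e\gamma$ is an active vector of $L_g$, with
dual vector $\gamma^{-1}w$. The map $\gamma\mapsto e\gamma$ is injective on
$P(\Q)\backslash G(\Q)$, and $|\Phi|$ is invariant under \eqref{inv}. Hence
\begin{equation}\label{fold}
 \int_{\mathcal A}|\Phi|^2d\mu\ll\frac{q^\ve}M
 \int_{\substack{G(\Q)\backslash G(\A)\\ 1\le M|\det g|\le2}}
 |\Phi(g)|^2\,\#\{x\in L_g\text{ active}\}\,dg .
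\end{equation}

Let $g^1\in G(\A)^1$ be the rescaling of $g$ by a positive real number, and put
$y=q^{-1/(4N)}\ge M^{-1/N}$. If $n_y(g^1)=0$, then Mahler's transference theorem shows that
$L_g$ has a basis of vectors of length $\ll M^{-1/N}/y\le q^{-1/(2N)}$. By Lemma \ref{count}
and \eqref{norm}, such $g$ contribute $\ll\nu q^{-1/(4N^2)+\ve}$ to \eqref{fold}.

If $n_y(g^1)\ge1$, we count all vectors of length at most $2$. By Poisson summation with a
majorant whose Fourier transform has small support, there are $\ll Mn_y(g^1)$ of them. By
Lemma \ref{cusp}, such $g$ contribute $\ll\nu q^\ve H^{2b}y$. Altogether,
\[
 \int_{\mathcal A}|\Phi|^2d\mu\ll\nu H^{2b}q^{-1/(4N^2)+\ve}.
\]
The same argument, with the trivial bound $O(M)$ in place of Lemma \ref{count}, gives
$\int|\Phi|^2d\mu\ll\nu H^{2b}q^\ve$.

Finally, write $F=F_1+F_2$ in \eqref{unf}, as in Lemma \ref{supp}. The function $F_1$ is
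supported on $\mathcal A$, and $\int|F_1|^2d\mu\ll\nu q^\ve$ by \eqref{pars}. By
Cauchy--Schwarz,
\[
 \frac{\nu\,|\cS(Y)|}X\ll\nu H^bq^\ve\big(q^{-1/(8N^2)}+q^{-5}\big).
\]
This proves Proposition \ref{prop}, and with it Theorem \ref{thm}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABPS} A.-M. Aubert, P. Baum, R. Plymen and M. Solleveld, \emph{Depth and the local Langlands correspondence}, Arbeitstagung Bonn 2013, Birkh\"auser, 2016.
\bibitem{Ba} E. M. Baruch, \emph{A proof of Kirillov's conjecture}, Ann. of Math. 158 (2003).
\bibitem{Be} J. Bernstein, \emph{$P$-invariant distributions on $GL(N)$ and the classification of unitary representations of $GL(N)$}, Lecture Notes in Math. 1041, 1984.
\bibitem{Ber} F. Berta, \emph{Subconvexity problem on $GL_3$ over number fields: the twist aspect}, arXiv:2602.20095.
\bibitem{Bl} V. Blomer, \emph{Subconvexity for twisted $L$-functions on $GL(3)$}, Amer. J. Math. 134 (2012).
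\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).
\bibitem{FLO} B. Feigon, E. Lapid and O. Offen, \emph{On representations distinguished by unitary groups}, Publ. Math. IH\'ES 115 (2012).
\bibitem{HB} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. 155 (2002).
\bibitem{HM} R. Holowinsky and R. Munshi, \emph{Level aspect subconvexity for Rankin--Selberg $L$-functions}, arXiv:1203.1300.
\bibitem{HMN} Y. Hu, Ph. Michel and P. D. Nelson, \emph{The subconvexity bound for triple product and Rankin--Selberg $L$-functions}, preprint, 2022.
\bibitem{HN} Y. Hu and P. D. Nelson, \emph{Subconvex bounds for $U_{n+1}\times U_n$ in horizontal aspects}, preprint, 2023.
\bibitem{Hu} B. Huang, \emph{Hybrid subconvexity bounds for twisted $L$-functions on $GL(3)$}, Sci. China Math. 64 (2021).
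\bibitem{J} H. Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. 178 (2010).
\bibitem{KMS} S. Kumar, R. Munshi and S. K. Singh, \emph{Sub-convexity bound for $GL(3)\times GL(2)$ $L$-functions: hybrid level aspect}, arXiv:2103.03552.
\bibitem{XL} Xiannan Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, IMRN (2010).
\bibitem{Li} Xiaoqing Li, \emph{Bounds for $GL(3)\times GL(2)$ $L$-functions and $GL(3)$ $L$-functions}, Ann. of Math. 173 (2011).
\bibitem{Lin} Y. Lin, \emph{Bounds for twists of $GL(3)$ $L$-functions}, J. Eur. Math. Soc. 23 (2021).
\bibitem{Ma} N. Matringe, \emph{Essential Whittaker functions for $GL(n)$}, Doc. Math. 18 (2013).
\bibitem{MV} Ph. Michel and A. Venkatesh, \emph{The subconvexity problem for $GL_2$}, Publ. Math. IH\'ES 111 (2010).
\bibitem{Mi} P. Mitra, \emph{The subconvexity problem for symmetric square $L$-functions in level aspect}, arXiv:2609.04155.
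\bibitem{Miy} M. Miyauchi, \emph{Whittaker functions associated to newforms for $GL(n)$ over $p$-adic fields}, J. Math. Soc. Japan 66 (2014).
\bibitem{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
\bibitem{MS} W. M\"uller and B. Speh, \emph{Absolute convergence of the spectral side of the Arthur trace formula for $GL_n$}, Geom. Funct. Anal. 14 (2004).
\bibitem{Mu} R. Munshi, \emph{The circle method and bounds for $L$-functions, IV}, Ann. of Math. 182 (2015).
\bibitem{N} P. D. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.
\bibitem{NV} P. D. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).
\bibitem{Sh} F. Shahidi, \emph{Eisenstein series and automorphic $L$-functions}, Amer. Math. Soc., 2010.
\bibitem{ST} K. Soundararajan and J. Thorner, \emph{Weak subconvexity without a Ramanujan hypothesis}, Duke Math. J. 168 (2019).
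\bibitem{St} E. Stade, \emph{Archimedean $L$-factors on $GL(n)\times GL(n)$ and generalized Barnes integrals}, Israel J. Math. 127 (2002).
\bibitem{Ye} Z. Ye, \emph{The second moment of Rankin--Selberg $L$-function and hybrid subconvexity bound}, arXiv:1404.2336.
\end{thebibliography}
\end{document}
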